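# The One-Shot Cost of Quantum State Redistribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Redistribution of a single copy of a quantum state is studied, where the sender and the receiver both hold quantum side information and share unlimited entanglement. The minimal one-way communication cost is characterized by a semidefinite program of size polynomial in the local dimensions, up to a slack $\delta$ in the error and $\log(6/\delta^2)$ qubits. At error $\varepsilon$, the value of the program is at most $2I(C;R|B)/\varepsilon^2+O(1)$. Furthermore, if the conditional mutual information lies below a threshold that depends on the error alone, then no communication is needed, whatever the dimensions.

## I. Introduction

Compression with side information is a basic task in network communication. Slepian and Wolf [1] determined the optimal rate for a memoryless classical source. In an interactive protocol, however, each message is sent only once, and both parties already know something about it. Braverman and Rao [2] compressed such messages at a cost governed by the conditional mutual information, and thereby connected information measures with communication complexity.

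The quantum counterpart is *state redistribution*. Alice holds the systems $A$ and $C$, Bob holds $B$, and a reference system $R$ purifies their state. The goal is to hand $C$ to Bob while preserving the joint state. Luo and Devetak [3] showed that $\frac12 I(C;R|B)$ qubits per copy are necessary, and Devetak and Yard [4] showed that this rate is achievable. Ye, Bai, and Wang [5] gave a proof by decoupling. When only one party has side information, the task reduces to state merging or state splitting. For those tasks, the one-shot cost is given by a smooth max-information [6], [7], and refined asymptotic results are available as well [8].

Less is known for a single copy with side information at both ends. Berta, Christandl, and Touchette [9] gave upper and lower bounds in terms of smooth entropies, which do not match in general (see also [10]). Anshu, Devabathini, and Jain [11] obtained matching bounds, but their expression is an optimization over an auxiliary register of unbounded dimension and a unitary acting on it. Improved explicit upper bounds were derived by Anshu, Jain, and Warsi [12] and by Anshu *et al.* [13]. The latter work identifies a near-optimal characterization of the one-shot cost as an important open problem.

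A related question concerns states with a small conditional mutual information. If $I(C;R|B)=0$, then the structure theorem for quantum Markov chains [14] leads to a protocol without communication (see [13]). This argument does not extend to small positive values, as such states can be far from every Markov chain [15]. Fawzi and Renner [16] showed that Bob can nonetheless generate a system with nearly the right correlations with $B$ and $R$. Redistribution asks for more, since the correlations with Alice must be restored too.

In this paper, we characterize the one-shot cost by a semidefinite program that has no auxiliary system. We then bound the program in terms of the conditional mutual information. Finally, we show that approximate Markov chains can be redistributed without communication. All constants are independent of the dimensions.

Our starting point is the coding scheme of Pereg, Deppe, and Boche for quantum channel state masking [17], which builds on work of Dupuis [18]. There, the desired state is first produced by a linear map that is not a physical operation. A single random choice is shown to satisfy two decoupling conditions, and Uhlmann's theorem turns one condition into an encoder and the other into a decoder. The entanglement rate enters the two conditions with opposite signs, so it can be used to balance them. We follow this plan with two changes. The decoupling conditions are established as operator inequalities. In addition, each term of the linear map is given its own entanglement rate, and these rates are used in superposition. With this freedom, the two conditions turn out to be necessary as well as sufficient.

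Several ingredients come from operator space theory. The two norms in our formula are the Haagerup norm and its transpose. They appear together in the operator space Grothendieck inequality of Pisier and Shlyakhtenko [19] and Haagerup and Musat [20]. Regev and Vidick [21] proved that inequality using embezzlement [22] and random phases, and our Lemma 5 is a variant of their construction. For games without communication, the inequality yields semidefinite programs that approximate the entangled value within a constant factor [23], [24]. A constant loss in fidelity is too large for coding. Here, the bound on the second norm is identified with the dimension of the message, and a few additional qubits make the loss arbitrarily small.

## II. Definitions and Related Work

### A. Notation, States, and Information Measures

All Hilbert spaces are finite-dimensional. A system and its Hilbert space are denoted by the same letter, and $|A|$ is the dimension of $A$. Identity operators on untouched systems are omitted. We write $\|\cdot\|$ for the Euclidean norm and the operator norm, and $\|\cdot\|_1$ for the trace norm. The imaginary unit is $\mathrm i$, and $\log$ has base 2.

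The entropy of a state is $H(\rho)=-\mathrm{Tr}(\rho\log\rho)$, and
$$I(C;R|B)=H(BC)+H(BR)-H(B)-H(BCR).$$
The purified distance is $P(\rho,\sigma)=(1-\|\sqrt\rho\sqrt\sigma\|_1^2)^{1/2}$. Powers and logarithms of a density operator are taken on its support, and are zero on its kernel. The maximally entangled state $|\Phi_N\rangle=N^{-1/2}\sum_{a=1}^N|a,a\rangle$ satisfies
$$(g\otimes \mathbb 1)|\Phi_N\rangle=(\mathbb 1\otimes g^T)|\Phi_N\rangle \tag{1}$$
for every $N\times N$ matrix $g$.

### B. Source Model

It is convenient to treat a more general task. A *conversion* is a pair of pure states, an initial state $|\psi\rangle_{A_1B_1R}$ and a target state $|\phi\rangle_{A_2B_2R}$. Alice begins with $A_1$ and ends with $A_2$, Bob begins with $B_1$ and ends with $B_2$, and neither has access to $R$.

*Redistribution* of $|\psi\rangle_{ACBR}$ is the conversion with
$$A_1=AC,\qquad B_1=B,\qquad A_2=A,\qquad B_2=BC,\qquad |\phi\rangle=|\psi\rangle .$$

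### C. Coding

**Definition 1.** A $(d,\varepsilon)$ code for a conversion consists of a pure state $|\mu\rangle_{G_AG_B}$, an encoding channel $\mathcal F_{A_1G_A\to A_2M}$ with $|M|=d$, and a decoding channel $\mathcal D_{MB_1G_B\to B_2}$, such that
$$P\big((\mathcal D\circ\mathcal F)(\psi\otimes\mu),\,\phi\big)\le\varepsilon .$$
Alice holds $G_A$, Bob holds $G_B$, and the message $M$ is sent over a noiseless channel. The dimensions of $G_A$ and $G_B$ are arbitrary. The *one-shot cost* $\mathbb Q_\varepsilon$ is the least value of $\log d$ for which a $(d,\varepsilon)$ code exists, and is infinite if there is none. In particular, $\mathbb Q_\varepsilon=0$ means that no message is needed.

*Remark 1.* To construct a code, it suffices to give contractions $F:A_1G_A\to A_2G_AM$ and $D:MB_1G_B\to B_2G_B$. Each of them is a Kraus operator of some channel. Applying those channels and discarding $G_AG_B$ results in a state $\omega$ with
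$$\langle\phi|\omega|\phi\rangle\ge|\langle\phi,\mu|DF|\psi,\mu\rangle|^2 .$$

### D. Related Work

The following results serve for comparison, and are not used in our proofs. We start with many copies.

**Theorem 1** (see [3], [4], [9]). For redistribution and every $\varepsilon\in(0,1)$,
$$\lim_{n\to\infty}\tfrac1n\,\mathbb Q_\varepsilon(\psi^{\otimes n})=\tfrac12 I(C;R|B)_\psi .$$

For a single copy, decoupling with maximally entangled resources gives a bound in terms of smooth min- and max-entropies.

**Theorem 2** (see [9], [10]). Redistribution is possible with
$$\tfrac12\big[H^\varepsilon_{\max}(C|B)_\psi-H^\varepsilon_{\min}(C|BR)_\psi\big]+O(\log(1/\varepsilon)) \tag{2}$$
qubits, and with an error that tends to zero with $\varepsilon$.

*Remark 2.* Touchette [25] stated an upper bound of the form $O((I(C;R|B)+1)/\varepsilon^2)$, obtained by combining Theorem 2 with the substate theorem [26]. We do not rely on that derivation, because (2) is not bounded by any function of $I(C;R|B)$ and $\varepsilon$ (see Section IV-D). Theorem 9 below gives an independent proof of a bound of his form, with a logarithmic additive term.

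**Theorem 3** (see [16]). For every state $\rho_{RBC}$, there is a channel $\mathcal R_{B\to BC}$ such that
$$P(\mathcal R(\rho_{RB}),\rho_{RBC})^2\le 1-2^{-I(C;R|B)_\rho}.$$

## III. Information Theoretic Tools

This section contains the three ingredients of our coding scheme. They are proved in Appendix A.

Every linear operator $T:A_1B_1\to A_2B_2$ has finite decompositions $T=\sum_jX_j\otimes Y_j$, with $X_j:A_1\to A_2$ and $Y_j:B_1\to B_2$. Taking the infimum over those, define
$$\|T\|_{\to}=\inf\Big\|\sum_jX_j^\dagger X_j\Big\|^{1/2}\Big\|\sum_jY_jY_j^\dagger\Big\|^{1/2},\qquad
\|T\|_{\leftarrow}=\inf\Big\|\sum_jX_jX_j^\dagger\Big\|^{1/2}\Big\|\sum_jY_j^\dagger Y_j\Big\|^{1/2}. \tag{3}$$
Thus, $\|T\|_\to\le1$ means that $T$ is a contraction by Alice followed by a contraction by Bob, where Alice passes the index $j$ to Bob. In $\|T\|_\leftarrow$, the index travels in the other direction.

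The two infima may be attained by different decompositions. However, those can be chosen to differ only by scalar weights. This fact is known (see [19]).

**Lemma 4.** The expressions in (3) are norms, both are at least $\|T\|$, and both infima are attained. If $\|T\|_\to\le1$ and $\|T\|_\leftarrow\le t$, then there are a decomposition $T=\sum_jX_j\otimes Y_j$ and weights $\lambda_j>0$ such that
$$\sum_jX_j^\dagger X_j\preceq\mathbb 1,\quad \sum_jY_jY_j^\dagger\preceq\mathbb 1,\quad \sum_j\lambda_jX_jX_j^\dagger\preceq t\mathbb 1,\quad \sum_j\lambda_j^{-1}Y_j^\dagger Y_j\preceq t\mathbb 1. \tag{4}$$

Next, we remove the weights by letting the $j$th term consume about $\log\lambda_j$ ebits. To keep the terms coherent, the resource state is a superposition of maximally entangled states of different sizes (cf. [21], [22]).

**Lemma 5.** Let $\|T\|_\to\le1$, $\|T\|_\leftarrow\le t$, and $\eta>0$. There exist a state $|\mu\rangle_{G_AG_B}$ and finitely many operators $x_k:A_1G_A\to A_2G_A$ and $y_k:B_1G_B\to B_2G_B$ such that
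$$\sum_kx_k^\dagger x_k\preceq\mathbb 1,\quad \sum_ky_ky_k^\dagger\preceq\mathbb 1,\quad \sum_kx_kx_k^\dagger\preceq(1+\eta)t\mathbb 1,\quad \sum_ky_k^\dagger y_k\preceq(1+\eta)t\mathbb 1, \tag{5}$$
and
$$\Big\|\langle\mu|\sum_kx_k\otimes y_k|\mu\rangle-T\Big\|\le\eta. \tag{6}$$

The last tool compresses the index $k$ into a message of dimension $d$.

**Theorem 6** (Operator decoupling). Let $x_k:\mathcal H\to\mathcal H'$ be finitely many operators, where $\dim\mathcal H'\ge\dim\mathcal H$, such that $\sum_kx_k^\dagger x_k=\mathbb 1$ and $\sum_kx_kx_k^\dagger\preceq s\mathbb 1$. Let $w_{mk}$ be independent and uniform on $\{\pm1,\pm\mathrm i\}$, and set
$$X_w=\frac1{\sqrt d}\sum_{m=1}^d\sum_kw_{mk}\,x_k\otimes|m\rangle_M .$$
Then there are isometries $U_w:\mathcal H\to\mathcal H'\otimes M$ such that
$$\mathbb E\,(X_w-U_w)^\dagger(X_w-U_w)\preceq\frac sd\,\mathbb 1 .$$

For $d\gg s$, applying $X_w$ to one share of a pure state hardly changes the state of the other shares. In this sense the choice of $w$ is masked from them, and $U_w$ plays the role of the Uhlmann isometry in [17].

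## IV. Main Results

### A. One-Shot Cost

Given a conversion, define
$$\mathsf Q_\varepsilon=\min\Big\{\log t\;:\;t\ge1,\ \ \|T\|_\to\le1,\ \ \|T\|_\leftarrow\le t,\ \ \mathrm{Re}\,\langle\phi|T|\psi\rangle\ge\sqrt{1-\varepsilon^2}\Big\}, \tag{7}$$
where the minimum is over $t$ and $T:A_1B_1\to A_2B_2$. The value is infinite if the constraints cannot be met, which never happens for redistribution.

**Theorem 7.** For every conversion, and in particular for redistribution,
$$\mathsf Q_\varepsilon\le\mathbb Q_\varepsilon\qquad\text{and}\qquad \mathbb Q_{\varepsilon+\delta}\le\mathsf Q_\varepsilon+\log\frac6{\delta^2},$$
for all $0\le\varepsilon<1$ and $0<\delta\le1-\varepsilon$.

Theorem 7 is proved in Appendix B. In the direct part, Theorem 6 is applied twice with the same random phases, once to Alice's operators and once to the adjoints of Bob's. In the converse part, we show that the entanglement resources can be removed from any code, leaving an operator that is feasible in (7).

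We now write (7) as a semidefinite program. For an operator $X$, let $|X\rangle\!\rangle=\sum_aX|a\rangle\otimes|a\rangle$. Then
$$T=\sum_jX_j\otimes Y_j\ \longmapsto\ \widehat T=\sum_j|X_j\rangle\!\rangle\langle\!\langle Y_j^\dagger|$$
is a linear bijection that rearranges the matrix entries.

**Corollary 8.** The number $2^{\mathsf Q_\varepsilon}$ is the minimum of $t\ge1$ over $T,J,K,J',K'$ such that $\mathrm{Re}\langle\phi|T|\psi\rangle\ge\sqrt{1-\varepsilon^2}$ and
$$\begin{pmatrix}J&\widehat T\\ \widehat T^\dagger&K\end{pmatrix}\succeq0,\qquad \mathrm{Tr}_{A_2}J\preceq\mathbb 1,\qquad \mathrm{Tr}_{B_1}K\preceq\mathbb 1,$$
$$\begin{pmatrix}J'&\widehat T\\ \widehat T^\dagger&K'\end{pmatrix}\succeq0,\qquad \mathrm{Tr}_{A_1}J'\preceq t\mathbb 1,\qquad \mathrm{Tr}_{B_2}K'\preceq t\mathbb 1 .$$

To see this, note that such a block matrix is positive semidefinite exactly when it has the form $\sum_j|v_j\rangle\langle v_j|$ with $|v_j\rangle=|X_j\rangle\!\rangle\oplus|Y_j^\dagger\rangle\!\rangle$. The corner block then says that $T=\sum_jX_j\otimes Y_j$. The partial traces are the operator sums in (3), up to transposition. Hence the two lines are equivalent to $\|T\|_\to\le1$ and $\|T\|_\leftarrow\le t$, respectively.

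*Remark 3.* For redistribution, the block matrices have order $|C|(|A|^2+|B|^2)$. The entanglement resources do not appear in the program, although the converse allows them to be arbitrarily large.

### B. Conditional Mutual Information Bound

From here on, we consider redistribution. The next result can be regarded as a conditional version of the substate theorem.

**Theorem 9.** For every pure state $\psi_{ACBR}$ and every $\varepsilon\in(0,1)$,
$$\mathsf Q_\varepsilon\le\frac{2I(C;R|B)_\psi}{\varepsilon^2}+3\log e .$$
Hence, for $0<\delta\le1-\varepsilon$,
$$\mathbb Q_{\varepsilon+\delta}\le\frac{2I(C;R|B)_\psi}{\varepsilon^2}+2\log\frac1\delta+7 .$$

Theorem 9 is proved in Appendix C. We use an analytic family of operators on a strip, of the kind that Wilde [27] and Junge *et al.* [28] used for recovery maps. The family has a bounded forward norm on one edge of the strip and a bounded backward norm on the other. An average along the first edge is also an integral along the second, and so it is bounded in both norms.

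*Remark 4.* Consider a two-party protocol with $r$ messages, a purified input, and isometric local operations. Let $I_k$ be the conditional mutual information between the $k$th message and the reference, given the receiver's systems. Apply Theorem 9 to each message, with both error parameters equal to $\varepsilon/(2r)$. By the triangle inequality and the monotonicity of $P$, the final state is reproduced within $\varepsilon$ using at most
$$\frac{8r^2}{\varepsilon^2}\sum_{k=1}^rI_k+r\Big(2\log\frac{2r}\varepsilon+7\Big)$$
qubits. This is the type of compression used in Touchette's direct sum argument [25].

### C. Redistribution Without Communication

Theorem 9 leaves a message of logarithmic length even when the conditional mutual information is tiny. In that regime, the message can be removed altogether.

**Theorem 10.** Let $\varepsilon\in(0,1)$. If $I(C;R|B)_\psi\le\exp(-(4/\varepsilon)^6)$, then $\mathbb Q_\varepsilon=0$.

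Theorem 10 is proved in Appendix D, along with the following consequence for approximate Markov chains.

**Corollary 11.** Let $\varepsilon\in(0,1)$, and let $\rho_{RBC}$ satisfy $I(C;R|B)_\rho\le\exp(-(4/\varepsilon)^6)$. There exist states $\mu_G$ and $\nu_K$ and an isometry $V_{BG\to BCK}$ such that
$$P\big(V(\rho_{RB}\otimes\mu_G)V^\dagger,\ \rho_{RBC}\otimes\nu_K\big)\le\varepsilon .$$

*Remark 5.* Theorem 3 has a far better error bound, but it places no condition on the system that the recovery map discards. In Corollary 11, Bob starts from an independent mixed state, and the discarded system $K$ is decoupled from all of $RBC$.

### D. Example: A Rarely Active Source

Let $0<p\le\frac12$, and consider
$$|\theta\rangle=\sqrt{1-p}\,|0,0\rangle+\sqrt{p/N}\,\sum_{a=1}^N|a,a\rangle .$$

First, suppose that $\theta$ is the state of $CR$, while $A$ and $B$ are trivial. A decomposition then has the form $T=\sum_j|v_j\rangle\langle u_j|$ on $C$, so $\|T\|_\to=\|T\|$ and $\|T\|_\leftarrow=\|T\|_1$. By von Neumann's trace inequality, the largest value of $\mathrm{Re}\,\mathrm{Tr}(\theta_CT)$ under the norm constraints is $1-p+p(t-1)/N$, for $1\le t\le N+1$. Therefore,
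$$\mathsf Q_\varepsilon=\log\Big(1+N\max\Big\{0,\ 1-\frac{1-\sqrt{1-\varepsilon^2}}p\Big\}\Big).$$
Take $\varepsilon\le\frac12$ and $p=2\varepsilon^2$. Then $\mathsf Q_\varepsilon\ge\log N-1$, whereas $I(C;R|B)=2H(C)\le2+4\varepsilon^2\log N$. By Theorem 7,
$$\mathbb Q_\varepsilon\ge\frac{I(C;R|B)-2}{4\varepsilon^2}-1 .$$
Thus the leading term in Theorem 9 is optimal up to a constant factor.

Next, suppose that $\theta$ is the state of $CA$, while $B$ and $R$ are trivial. Let $p=\frac12$ and $\varepsilon\le\frac14$. Every state within distance $\varepsilon$ of $\theta_C$ has weight at least $\frac14$ on $|0\rangle$. It is also within distance $\frac14+\frac1{\sqrt2}<1$ of the uniform state on the other $N$ levels. Hence $H^\varepsilon_{\min}(C)\le2$ and $H^\varepsilon_{\max}(C)\ge\log N-O(1)$. The bound (2) therefore grows like $\frac12\log N$, although $I(C;R|B)=0$ and $\mathbb Q_\varepsilon=0$.

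## V. Summary and Concluding Remarks

We determined the one-shot cost of entanglement-assisted state redistribution, up to a slack $\delta$ in the error and $\log(6/\delta^2)$ qubits. The answer is a finite semidefinite program, and it applies to every conversion between pure states. We also bounded the cost in terms of the conditional mutual information, and showed that it vanishes below a threshold that does not depend on the dimensions.

As in channel state masking [17], the encoder and the decoder arise from two decoupling conditions on one random choice. Here, those conditions are controlled by the last two inequalities in (4). A single entanglement rate corresponds to a weight $\lambda_j$ that does not depend on $j$. The converse shows why variable weights are the right generalization. In an arbitrary code, they are the ratios between the final and the initial Schmidt probabilities of the shared systems.

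The results have several limitations. They concern one-way communication, and they do not count the entanglement consumed. We have not evaluated the second-order asymptotics of (7) for $\psi^{\otimes n}$. The threshold in Theorem 10 is exponentially small, and we do not know whether a threshold polynomial in $\varepsilon$ would suffice.

## Appendix A: Proofs for Section III

### A. Proof of Lemma 4

An operator $T=\sum_jX_j\otimes Y_j$ is the product of the row $(\mathbb 1\otimes Y_j)_j$ and the column $(X_j\otimes\mathbb 1)_j$. Hence $\|T\|\le\|T\|_\to$. Exchanging the parties gives $\|T\|\le\|T\|_\leftarrow$.

Rescaling $X_j\mapsto cX_j$ and $Y_j\mapsto Y_j/c$ makes the two factors in either expression of (3) equal. We call such a decomposition balanced. Concatenating balanced decompositions gives the triangle inequality, and homogeneity is clear.

Now let $T\neq0$. For a unitary matrix $u$, the substitution
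$$X_j\mapsto\sum_ku_{jk}X_k,\qquad Y_j\mapsto\sum_k\bar u_{jk}Y_k \tag{8}$$
preserves $T$ and all four operator sums in (3). If either list is linearly dependent, then a suitable $u$ makes one of its members zero. That term can be deleted without increasing any of the sums. We may therefore assume that both lists are linearly independent, in which case their length is the rank of the tensor $T$. Balanced decompositions of this length with a bounded value form a compact set, so the infima are attained.

Choose balanced optimal decompositions of this length, $(X_j,Y_j)$ for $\|T\|_\to$ and $(X_j',Y_j')$ for $\|T\|_\leftarrow$. They are two rank factorizations of the same tensor. Hence $X'=\Gamma X$ and $Y'=(\Gamma^T)^{-1}Y$ for some invertible scalar matrix $\Gamma$.

Take a singular value decomposition $\Gamma=u_1\,\mathrm{diag}(\sqrt{\lambda_j})\,u_2$. Apply (8) to the first decomposition with $u_2$, and to the second with $u_1^\dagger$. Afterwards, $X'_j=\lambda_j^{1/2}X_j$ and $Y'_j=\lambda_j^{-1/2}Y_j$, which gives (4). ∎

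### B. Proof of Lemma 5

Take the decomposition in (4). Choose a rational number $r=p/q$ with $1<r\le1+\eta$, and integers $n_j$ such that $\lambda_j\le r^{n_j}<r\lambda_j$. Let $N>\max_j|n_j|$, and set $D_\ell=p^\ell q^{N-\ell}$ for $1\le\ell\le N$. Then $D_\ell/D_{\ell'}=r^{\ell-\ell'}$.

Let $G_A$ and $G_B$ be copies of $\bigoplus_{\ell=1}^N\mathbb C^{D_\ell}$, and let $\Pi_\ell$ project onto the $\ell$th summand. Define
$$|\mu\rangle=\sum_{\ell=1}^N\sum_{a=1}^{D_\ell}\frac1{\sqrt{ND_\ell}}\,|\ell,a\rangle_{G_A}|\ell,a\rangle_{G_B}.$$
The new index is $k=(j,\ell,a,b)$. Here both $\ell$ and $\ell'=\ell-n_j$ lie in $\{1,\dots,N\}$, while $1\le a\le D_\ell$ and $1\le b\le D_{\ell'}$. Set
$$x_k=\frac{X_j\otimes|\ell',b\rangle\langle\ell,a|}{\sqrt{D_{\ell'}}},\qquad y_k=\frac{Y_j\otimes|\ell',b\rangle\langle\ell,a|}{\sqrt{D_\ell}} .$$
For fixed $j$ and $\ell$,
$$\sum_{a,b}x_k^\dagger x_k=X_j^\dagger X_j\otimes\Pi_\ell,\qquad \sum_{a,b}x_kx_k^\dagger=r^{n_j}X_jX_j^\dagger\otimes\Pi_{\ell'},$$
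$$\sum_{a,b}y_ky_k^\dagger=Y_jY_j^\dagger\otimes\Pi_{\ell'},\qquad \sum_{a,b}y_k^\dagger y_k=r^{-n_j}Y_j^\dagger Y_j\otimes\Pi_\ell .$$
Summing over $\ell$ and $j$ and using (4), we obtain (5).

Furthermore, $\langle\mu|x_k\otimes y_k|\mu\rangle=(ND_\ell D_{\ell'})^{-1}X_j\otimes Y_j$. For each $j$, there are $N-|n_j|$ admissible values of $\ell$. Hence
$$\langle\mu|\sum_kx_k\otimes y_k|\mu\rangle=\sum_j\Big(1-\frac{|n_j|}N\Big)X_j\otimes Y_j ,$$
and (6) holds for sufficiently large $N$. ∎

### C. Proof of Theorem 6

Let $S_w=X_w^\dagger X_w$. Since $\sum_kx_k^\dagger x_k=\mathbb 1$,
$$S_w-\mathbb 1=\frac1d\sum_m\sum_{k\ne k'}\bar w_{mk}w_{mk'}\,x_k^\dagger x_{k'} .$$
The phases satisfy $\mathbb Ew_{mk}=\mathbb Ew_{mk}^2=0$. Thus, for $k\ne k'$ and $l\ne l'$, the expectation of $\bar w_{mk}w_{mk'}\bar w_{m'l}w_{m'l'}$ is $1$ if $(m',l,l')=(m,k',k)$, and $0$ otherwise. It follows that
$$\mathbb E(S_w-\mathbb 1)^2=\frac1d\sum_{k\ne k'}x_k^\dagger x_{k'}x_{k'}^\dagger x_k\preceq\frac sd\sum_kx_k^\dagger x_k=\frac sd\,\mathbb 1 .$$

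By the assumption on the dimensions, there is a polar decomposition $X_w=U_w\sqrt{S_w}$ in which $U_w$ is an isometry. Then
$$(X_w-U_w)^\dagger(X_w-U_w)=(\sqrt{S_w}-\mathbb 1)^2\preceq(S_w-\mathbb 1)^2 ,$$
because $|\sqrt v-1|\le|v-1|$ for all $v\ge0$. Taking the expectation proves the theorem. ∎

## Appendix B: Proof of Theorem 7

### A. Achievability Proof

Assume that $\mathsf Q_\varepsilon$ is finite, and let $T$ and $t$ attain (7). Set
$$f=\sqrt{1-\varepsilon^2},\qquad d=\lceil5t/\delta^2\rceil\le6t/\delta^2 .$$
Apply Lemma 5 with a small $\eta>0$, to be chosen below. Write $|\xi\rangle=|\psi,\mu\rangle$ and $|\zeta\rangle=|\phi,\mu\rangle$, and let $z_k=y_k^\dagger:B_2G_B\to B_1G_B$. By (6),
$$\mathrm{Re}\sum_k\langle z_k\zeta|x_k\xi\rangle=\mathrm{Re}\,\langle\zeta|\sum_kx_k\otimes y_k|\xi\rangle\ge f-\eta. \tag{9}$$

First, we complete the two lists so that Theorem 6 applies. Enlarge their output spaces to
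$$\tilde A=A_2G_A\oplus A_1G_A,\qquad \tilde B=B_1G_B\oplus B_2G_B .$$
Add one index at which Alice's operator is $(\mathbb 1-\sum_kx_k^\dagger x_k)^{1/2}$, mapping into the second summand of $\tilde A$, and Bob's operator is zero. Add another index with the roles exchanged. Then $\sum_kx_k^\dagger x_k=\mathbb 1$ and $\sum_kz_k^\dagger z_k=\mathbb 1$.

The new operators are contractions whose ranges are orthogonal to the old ranges. Since $t\ge1$, both $\sum_kx_kx_k^\dagger$ and $\sum_kz_kz_k^\dagger$ remain at most $(1+\eta)t\mathbb 1$. The left-hand side of (9) is unchanged, where all vectors are now viewed in $\tilde A\tilde BR$.

Next, form $X_w$ from $(x_k)$ and $Z_w$ from $(z_k)$ as in Theorem 6, using the same phases for both. Let $U_w$ and $V_w$ be the corresponding isometries. The phases are orthonormal random variables, so (9) gives
$$\mathbb E\|X_w\xi-Z_w\zeta\|^2=\sum_k\|x_k\xi-z_k\zeta\|^2\le2-2f+2\eta .$$
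By Theorem 6, each of $\mathbb E\|(X_w-U_w)\xi\|^2$ and $\mathbb E\|(Z_w-V_w)\zeta\|^2$ is at most $(1+\eta)t/d$. Minkowski's inequality yields
$$\big(\mathbb E\|U_w\xi-V_w\zeta\|^2\big)^{1/2}\le\sqrt{2-2f+2\eta}+2\sqrt{(1+\eta)t/d}.$$
As $2\sqrt{t/d}\le2\delta/\sqrt5<\delta$, we can choose $\eta$, and then a realization $w$, such that
$$\|U_w\xi-V_w\zeta\|\le\sqrt{2-2f}+\delta. \tag{10}$$

We now define the code. Let $F$ be $U_w$ followed by the projection of $\tilde A$ onto $A_2G_A$. Let $D$ be the restriction of $V_w^\dagger$ to $MB_1G_B$. Both are contractions, and
$$\langle\zeta|DF|\xi\rangle=\langle V_w\zeta|U_w\xi\rangle .$$
Let $\omega$ be the output of the code in Remark 1, and let $f_1=\langle\phi|\omega|\phi\rangle^{1/2}$. Since $U_w\xi$ and $V_w\zeta$ are unit vectors, $f_1\ge1-\frac12\|U_w\xi-V_w\zeta\|^2$. Hence, by (10),
$$\sqrt{2-2f_1}\le\sqrt{2-2f}+\delta .$$

The function $\beta\mapsto\beta\sqrt{1-\beta^2/4}$ is increasing and $1$-Lipschitz on $[0,\sqrt2]$, and it maps $\sqrt{2-2v}$ to $\sqrt{1-v^2}$ for $v\in[0,1]$. Therefore $P(\omega,\phi)=\sqrt{1-f_1^2}\le\varepsilon+\delta$. The code has $\log d\le\mathsf Q_\varepsilon+\log(6/\delta^2)$, as required.

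### B. Converse Proof

Consider a $(d,\varepsilon)$ code. Let $U:A_1G_A\to A_2K_AM$ and $V:MB_1G_B\to B_2K_B$ be isometric extensions of its encoder and decoder. The vector $\langle\phi|VU|\psi,\mu\rangle$ in $K_AK_B$ has norm at least $\sqrt{1-\varepsilon^2}$. Denoting its normalization by $|\nu\rangle$, we have
$$\langle\phi,\nu|VU|\psi,\mu\rangle\ge\sqrt{1-\varepsilon^2}. \tag{11}$$
Thus $T=\langle\nu|VU|\mu\rangle$ satisfies the last constraint in (7). It remains to bound its two norms.

Take Schmidt decompositions $|\mu\rangle=\sum_a\sqrt{\mu_a}|a,a\rangle$ and $|\nu\rangle=\sum_b\sqrt{\nu_b}|b,b\rangle$. Define
$$U_m=\langle m|_MU,\qquad V_m=V|m\rangle_M,\qquad U_{mab}=\langle b|U_m|a\rangle,\qquad V_{mab}=\langle b|V_m|a\rangle .$$
Then
$$T=\sum_{m,a,b}\sqrt{\mu_a\nu_b}\;U_{mab}\otimes V_{mab}.$$

First, assign the factor $\sqrt{\mu_a}$ to Alice and $\sqrt{\nu_b}$ to Bob. We have
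$$\sum_{m,a,b}\mu_aU_{mab}^\dagger U_{mab}\preceq\sum_a\mu_a\langle a|U^\dagger U|a\rangle=\mathbb 1,\qquad
\sum_{m,a,b}\nu_bV_{mab}V_{mab}^\dagger\preceq\sum_b\nu_b\langle b|VV^\dagger|b\rangle\preceq\mathbb 1 .$$
Hence $\|T\|_\to\le1$.

Next, assign the factors the other way around. Each $U_m$ and each $V_m$ is a contraction, so
$$\sum_{m,a,b}\nu_bU_{mab}U_{mab}^\dagger\preceq\sum_{m,b}\nu_b\langle b|U_mU_m^\dagger|b\rangle\preceq d\,\mathbb 1,\qquad
\sum_{m,a,b}\mu_aV_{mab}^\dagger V_{mab}\preceq\sum_{m,a}\mu_a\langle a|V_m^\dagger V_m|a\rangle\preceq d\,\mathbb 1 .$$
Hence $\|T\|_\leftarrow\le d$, and therefore $\mathsf Q_\varepsilon\le\log d$. ∎

## Appendix C: Proof of Theorem 9

Write $\rho=|\psi\rangle\langle\psi|$ and $I=I(C;R|B)_\psi$. We begin with a lemma that will also be used in Appendix D.

**Lemma 12.** Let $\kappa$ be a probability density on $\mathbb R$ that extends analytically to a neighborhood of the strip $|\mathrm{Im}\,s|\le\frac12$. Suppose that it decays exponentially as $|\mathrm{Re}\,s|\to\infty$, uniformly in that strip. Then there is an operator $T_\kappa$ such that
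$$\|T_\kappa\|_\to\le1,\qquad \|T_\kappa\|_\leftarrow\le\int_{\mathbb R}|\kappa(s-\tfrac{\mathrm i}2)|\,ds,$$
$$1-\mathrm{Re}\langle\psi|T_\kappa|\psi\rangle\le(I\ln2)\,\sup_{s\in\mathbb R}\frac{\kappa(s)\sinh^2(\pi s)}\pi ,$$
provided that the supremum is finite.

*Proof.* Fix an orthonormal basis $\{|c\rangle\}$ of $C$. For $z\in\mathbb C$, define
$$X_c(z)=\rho_A^{-z}\langle c|\rho_{AC}^z,\qquad Y_c(z)=\rho_{BC}^z|c\rangle\rho_B^{-z},\qquad T(z)=\sum_cX_c(z)\otimes Y_c(z).$$
As an operator on $ACB$, this is $T(z)=\rho_{BC}^z\rho_B^{-z}\rho_A^{-z}\rho_{AC}^z$. It is entire in $z$ and bounded on the strip $0\le\mathrm{Re}\,z\le\frac12$.

If $\mathrm{Re}\,z=0$, then all four powers are contractions. Hence $\sum_cX_c^\dagger X_c\preceq\mathbb 1$ and $\sum_cY_cY_c^\dagger\preceq\mathbb 1$. If $\mathrm{Re}\,z=\frac12$, then
$$\sum_cX_cX_c^\dagger=\rho_A^{-z}\rho_A\rho_A^{-\bar z}\preceq\mathbb 1,\qquad \sum_cY_c^\dagger Y_c=\rho_B^{-\bar z}\rho_B\rho_B^{-z}\preceq\mathbb 1 .$$
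Thus, for every real $s$,
$$\|T(\mathrm is)\|_\to\le1,\qquad \|T(\tfrac12+\mathrm is)\|_\leftarrow\le1. \tag{12}$$

Let $g(z)=\langle\psi|T(z)|\psi\rangle$. The support projection of each marginal fixes $|\psi\rangle$. Therefore $g(0)=1$, and
$$g'(0)=-(\ln2)\,[H(BC)-H(B)-H(A)+H(AC)]=-I\ln2 ,$$
where we used $H(A)=H(BCR)$ and $H(AC)=H(BR)$.

The function $u=1-\mathrm{Re}\,g$ is harmonic and bounded on the strip. By (12) and Lemma 4, it is nonnegative on both edges. Apply the Poisson formula for the strip and drop the contribution of the right edge. This gives, for $0<x<\frac12$,
$$u(x)\ge\int_{\mathbb R}u(\mathrm is)\,\frac{\sin2\pi x}{\cosh2\pi s-\cos2\pi x}\,ds .$$
Divide by $x$ and let $x\downarrow0$. By Fatou's lemma and the identity $\cosh2\pi s-1=2\sinh^2\pi s$,
$$\int_{\mathbb R}u(\mathrm is)\,\frac\pi{\sinh^2\pi s}\,ds\le I\ln2. \tag{13}$$

Now define
$$T_\kappa=\int_{\mathbb R}\kappa(s)\,T(\mathrm is)\,ds=\int_{\mathbb R}\kappa(s-\tfrac{\mathrm i}2)\,T(\tfrac12+\mathrm is)\,ds ,$$
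where the two integrals agree by Cauchy's theorem. The norm bounds follow from (12) and the triangle inequality. The last bound follows from (13), since $1-\mathrm{Re}\langle\psi|T_\kappa|\psi\rangle=\int\kappa(s)u(\mathrm is)\,ds$. ∎

To prove Theorem 9, let $a=3+2I\ln2/\varepsilon^2$ and choose
$$\kappa(s)=\frac1Z\cdot\frac{\pi\sin^2(as)}{\sinh^2(\pi s)},$$
where $Z$ is the normalizing constant. This function is analytic for $|\mathrm{Im}\,s|<1$ and has the required decay.

To estimate $Z$, consider
$$h(s)=\frac1{\pi s^2}-\frac\pi{\sinh^2\pi s}\ge0 .$$
It is the derivative of $\coth\pi s-\frac1{\pi s}$, so its integral over $\mathbb R$ equals $2$. Since $\int_{\mathbb R}\frac{\sin^2(as)}{\pi s^2}\,ds=a$, we get
$$Z\ge a-2=1+2I\ln2/\varepsilon^2 .$$
By Lemma 12,
$$\mathrm{Re}\langle\psi|T_\kappa|\psi\rangle\ge1-\frac{I\ln2}Z\ge1-\frac{\varepsilon^2}2\ge\sqrt{1-\varepsilon^2}.$$

For real $s$, we have $|\sin(a(s-\frac{\mathrm i}2))|\le\cosh\frac a2$ and $|\sinh(\pi(s-\frac{\mathrm i}2))|=\cosh\pi s$. Hence
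$$\|T_\kappa\|_\leftarrow\le\frac{\cosh^2(a/2)}Z\int_{\mathbb R}\frac{\pi\,ds}{\cosh^2\pi s}=\frac{1+\cosh a}Z\le e^a .$$
Thus $\mathsf Q_\varepsilon\le a\log e=2I/\varepsilon^2+3\log e$. The second claim follows from Theorem 7, as $3\log e+\log6<7$. ∎

## Appendix D: Proof of Theorem 10 and Corollary 11

### Part 1: Rounding Without a Message

Theorem 6 is too weak when $d=1$. Instead, we replace the random phases by random matrices, much as in [19]. We then compare the signs of two commuting observables, in the spirit of Connes' joint distribution argument [29].

We need one fact from random matrix theory [30]. Let $g_1,g_2,\dots$ be independent $N\times N$ matrices from the Gaussian unitary ensemble, normalized so that $\mathbb Eg_h^2=\mathbb 1$. As $N\to\infty$, the moment $\frac1N\mathbb E\,\mathrm{Tr}(g_{h_1}\cdots g_{h_n})$ converges to the number of non-crossing pairings of $\{1,\dots,n\}$ that only match positions with equal indices.

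**Lemma 13.** Suppose that $\|T\|_\to\le1$, $\|T\|_\leftarrow\le1$, and $\mathrm{Re}\langle\phi|T|\psi\rangle\ge1-\gamma$, where $0<\gamma\le\frac1{64}$. Then there is a code with $d=1$ whose squared error is at most $8\gamma^{1/3}$.

*Proof.* Apply Lemma 5 with $t=1$ and $\eta=\gamma/10$, and divide every $x_k$ and $y_k$ by $\sqrt{1+\eta}$. All four sums in (5) are then at most $\mathbb 1$. With $|\xi\rangle=|\psi,\mu\rangle$ and $|\zeta\rangle=|\phi,\mu\rangle$,
$$\mathrm{Re}\,\langle\zeta|\sum_kx_k\otimes y_k|\xi\rangle\ge\frac{1-\gamma-\eta}{1+\eta}\ge1-1.2\gamma. \tag{14}$$

We first make all four sums equal to $\mathbb 1$. Enlarge Alice's input or output space so that the two have the same dimension, and extend the $x_k$ by zero. The positive operators
$$E=\mathbb 1-\sum_kx_k^\dagger x_k,\qquad E'=\mathbb 1-\sum_kx_kx_k^\dagger$$
then have the same trace $\tau$. If $\tau>0$, append the operators $\tau^{-1/2}\sqrt{E'}\,|b\rangle\langle a|\sqrt E$, for all input and output basis vectors, and pair each with zero on Bob's side. This adds exactly $E$ and $E'$ to the two sums. Do the same for Bob. Inequality (14) is unaffected.

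Let $\tilde A$ be the direct sum of Alice's input and output spaces. Regard $x_k$ as an operator on $\tilde A$ that maps the first summand to the second and vanishes on the second. Define $\tilde B$ likewise, and set $|\Theta\rangle=(|\xi\rangle+|\zeta\rangle)/\sqrt2$, a unit vector in $\tilde A\tilde BR$. For each $k$, form two pairs of Hermitian operators,
$$\Big(\frac{x_k+x_k^\dagger}{\sqrt2},\ \frac{y_k+y_k^\dagger}{\sqrt2}\Big),\qquad \Big(\frac{\mathrm i(x_k-x_k^\dagger)}{\sqrt2},\ \frac{-\mathrm i(y_k-y_k^\dagger)}{\sqrt2}\Big),$$
and list all of these pairs as $(a_h,b_h)$. Direct multiplication gives
$$\sum_ha_h^2=\mathbb 1,\qquad \sum_hb_h^2=\mathbb 1,\qquad \sum_ha_h\otimes b_h=\sum_k\big(x_k\otimes y_k+x_k^\dagger\otimes y_k^\dagger\big).$$
Hence, by (14),
$$\sum_h\|(a_h-b_h)\Theta\|^2=2-2\,\mathrm{Re}\,\langle\zeta|\sum_kx_k\otimes y_k|\xi\rangle\le2.4\gamma. \tag{15}$$

Now let Alice and Bob also share $\Phi_N$, and define their respective observables
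$$\mathbf a=\sum_ha_h\otimes g_h,\qquad \mathbf b=\sum_hb_h\otimes g_h^T .$$
These act on different systems. Let $(\alpha,\beta)$ be the outcomes obtained by drawing the matrices $g_h$ and then measuring both observables on $\Theta\otimes\Phi_N$. By (1),
$$(\mathbf a-\mathbf b)(\Theta\otimes\Phi_N)=\sum_h(a_h-b_h)\Theta\otimes(g_h\otimes\mathbb 1)\Phi_N .$$
Since $\frac1N\mathbb E\,\mathrm{Tr}(g_hg_{h'})$ equals $1$ for $h=h'$ and $0$ otherwise, (15) gives $\mathbb E(\alpha-\beta)^2\le2.4\gamma$.

The moments of $\alpha$ are
$$\mathbb E\alpha^n=\sum_{h_1,\dots,h_n}\langle\Theta|a_{h_1}\cdots a_{h_n}|\Theta\rangle\cdot\tfrac1N\mathbb E\,\mathrm{Tr}(g_{h_1}\cdots g_{h_n}).$$
Every nonempty non-crossing pairing contains an adjacent pair, which can be summed out using $\sum_ha_h^2=\mathbb 1$. By induction, each such pairing contributes $1$ in the limit. Thus $\mathbb E\alpha^n$ converges to the number of non-crossing pairings of $n$ points. By the method of moments, $\alpha$ converges in distribution to the semicircle law on $[-2,2]$, whose density is at most $1/\pi$.

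If $\alpha\beta\le0$, then $|\alpha-\beta|\ge|\alpha|$. Taking $\theta=2\gamma^{1/3}$, we obtain for sufficiently large $N$,
$$\Pr(\alpha\beta\le0)\le\Pr(|\alpha|\le\theta)+\frac{2.4\gamma}{\theta^2}\le\Big(\frac4\pi+0.6\Big)\gamma^{1/3}+o(1)\le2\gamma^{1/3}.$$
Therefore some realization of the matrices satisfies
$$\langle\Theta,\Phi_N|\,\mathrm{sgn}(\mathbf a)\otimes\mathrm{sgn}(\mathbf b)\,|\Theta,\Phi_N\rangle\ge1-4\gamma^{1/3}, \tag{16}$$
with the convention $\mathrm{sgn}(0)=0$.

The operator $\mathbf a$ is off-diagonal with respect to the two summands of $\tilde A$, and the sign function is odd. Hence $\mathrm{sgn}(\mathbf a)=F+F^\dagger$, where $F$ is a contraction from the first summand to the second. Similarly, $\mathrm{sgn}(\mathbf b)=D+D^\dagger$. The left-hand side of (16) equals
$$\mathrm{Re}\,\langle\zeta,\Phi_N|F\otimes D|\xi,\Phi_N\rangle .$$
Compressing $F$ and $D$ to the spaces before the enlargement does not change this number. By Remark 1, with the resource state $\mu\otimes\Phi_N$, we get a code with $d=1$ and squared error at most $1-(1-4\gamma^{1/3})^2\le8\gamma^{1/3}$. ∎

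### Part 2: Proof of Theorem 10

Let $L=(4/\varepsilon)^6$, so that $L\ge4^6$ and $I(C;R|B)\le e^{-L}$. Apply Lemma 12 with the Gaussian density
$$\kappa(s)=\sqrt{2\pi/L}\;e^{-2\pi^2s^2/L}.$$
Since $|\kappa(s-\frac{\mathrm i}2)|=e^{\pi^2/(2L)}\kappa(s)$, we have $\|T_\kappa\|_\leftarrow\le e^{\pi^2/(2L)}$. Moreover,
$$\frac{\kappa(s)\sinh^2\pi s}\pi\le e^{2\pi|s|-2\pi^2s^2/L}\le e^{L/2}.$$
Hence $1-\mathrm{Re}\langle\psi|T_\kappa|\psi\rangle\le e^{-L/2}\le1/L$.

The operator $T=e^{-\pi^2/(2L)}T_\kappa$ has both norms at most $1$, and
$$\mathrm{Re}\langle\psi|T|\psi\rangle\ge1-\frac1L-\frac{\pi^2}{2L}\ge1-\frac6L .$$
By Lemma 13 with $\gamma=6/L$, there is a code with $d=1$ whose squared error is at most
$$8(6/L)^{1/3}=\tfrac12\,6^{1/3}\varepsilon^2<\varepsilon^2 .$$
Thus $\mathbb Q_\varepsilon=0$. ∎

### Part 3: Proof of Corollary 11

Purify $\rho_{RBC}$ by a system $A$, and take the $(1,\varepsilon)$ code from Theorem 10. By (11), there are local isometries $U,V$ and pure states $\mu,\nu$ such that $(U\otimes V)|\psi,\mu\rangle$ is within purified distance $\varepsilon$ of $|\psi,\nu\rangle$. Tracing out $AK_A$ leaves the states $V(\rho_{RB}\otimes\mu_{G_B})V^\dagger$ and $\rho_{RBC}\otimes\nu_{K_B}$. The purified distance does not increase under a partial trace, which proves the claim. ∎

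## References

[1] D. Slepian and J. K. Wolf, "Noiseless coding of correlated information sources," *IEEE Trans. Inf. Theory*, vol. 19, 1973.

[2] M. Braverman and A. Rao, "Information equals amortized communication," *IEEE Trans. Inf. Theory*, vol. 60, 2014.

[3] Z. Luo and I. Devetak, "Channel simulation with quantum side information," *IEEE Trans. Inf. Theory*, vol. 55, 2009.

[4] I. Devetak and J. Yard, "Exact cost of redistributing multipartite quantum states," *Phys. Rev. Lett.*, vol. 100, 230501, 2008.

[5] M.-Y. Ye, Y.-K. Bai, and Z. D. Wang, "Quantum state redistribution based on a generalized decoupling," *Phys. Rev. A*, vol. 78, 030302, 2008.

[6] M. Berta, M. Christandl, and R. Renner, "The quantum reverse Shannon theorem based on one-shot information theory," *Commun. Math. Phys.*, vol. 306, 2011.

[7] A. Anshu, M. Berta, R. Jain, and M. Tomamichel, "Partially smoothed information measures," *IEEE Trans. Inf. Theory*, vol. 66, 2020.

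[8] M. Berta, H.-C. Cheng, R. Rubboli, and M. Tomamichel, "Strong converse exponent of quantum state merging," arXiv:2608.27202, 2026.

[9] M. Berta, M. Christandl, and D. Touchette, "Smooth entropy bounds on one-shot quantum state redistribution," *IEEE Trans. Inf. Theory*, vol. 62, 2016.

[10] N. Datta, M.-H. Hsieh, and J. Oppenheim, "An upper bound on the second order asymptotic expansion for the quantum communication cost of state redistribution," *J. Math. Phys.*, vol. 57, 2016.

[11] A. Anshu, V. K. Devabathini, and R. Jain, "Quantum communication using coherent rejection sampling," *Phys. Rev. Lett.*, vol. 119, 120506, 2017. Full version: arXiv:1410.3031.

[12] A. Anshu, R. Jain, and N. A. Warsi, "A one-shot achievability result for quantum state redistribution," *IEEE Trans. Inf. Theory*, vol. 64, 2018.

[13] A. Anshu, S. Bab Hadiashar, R. Jain, A. Nayak, and D. Touchette, "One-shot quantum state redistribution and quantum Markov chains," *IEEE Trans. Inf. Theory*, vol. 69, 2023.

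[14] P. Hayden, R. Jozsa, D. Petz, and A. Winter, "Structure of states which satisfy strong subadditivity of quantum entropy with equality," *Commun. Math. Phys.*, vol. 246, 2004.

[15] M. Christandl, N. Schuch, and A. Winter, "Entanglement of the antisymmetric state," *Commun. Math. Phys.*, vol. 311, 2012.

[16] O. Fawzi and R. Renner, "Quantum conditional mutual information and approximate Markov chains," *Commun. Math. Phys.*, vol. 340, 2015.

[17] U. Pereg, C. Deppe, and H. Boche, "Quantum channel state masking," arXiv:2006.05925, 2020.

[18] F. Dupuis, "The decoupling approach to quantum information theory," Ph.D. dissertation, Université de Montréal, 2010.

[19] G. Pisier and D. Shlyakhtenko, "Grothendieck's theorem for operator spaces," *Invent. Math.*, vol. 150, 2002.

[20] U. Haagerup and M. Musat, "The Effros–Ruan conjecture for bilinear forms on C\*-algebras," *Invent. Math.*, vol. 174, 2008.

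[21] O. Regev and T. Vidick, "Elementary proofs of Grothendieck theorems for completely bounded norms," *J. Operator Theory*, vol. 71, 2014.

[22] W. van Dam and P. Hayden, "Universal entanglement transformations without communication," *Phys. Rev. A*, vol. 67, 060302, 2003.

[23] T. Cooney, M. Junge, C. Palazuelos, and D. Pérez-García, "Rank-one quantum games," *Comput. Complexity*, vol. 24, 2015.

[24] O. Regev and T. Vidick, "Quantum XOR games," *ACM Trans. Comput. Theory*, vol. 7, 2015.

[25] D. Touchette, "Quantum information complexity," in *Proc. ACM Symp. Theory of Computing (STOC)*, 2015. See also arXiv:1409.4391.

[26] R. Jain, J. Radhakrishnan, and P. Sen, "A property of quantum relative entropy with an application to privacy in quantum communication," *J. ACM*, vol. 56, 2009.

[27] M. M. Wilde, "Recoverability in quantum information theory," *Proc. Royal Society A*, vol. 471, 2015.

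[28] M. Junge, R. Renner, D. Sutter, M. M. Wilde, and A. Winter, "Universal recovery maps and approximate sufficiency of quantum relative entropy," *Ann. Henri Poincaré*, vol. 19, 2018.

[29] A. Connes, "Classification of injective factors," *Ann. of Math.*, vol. 104, 1976.

[30] D. Voiculescu, "Limit laws for random matrices and free products," *Invent. Math.*, vol. 104, 1991.
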